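# Smoothed Versions of Roberts' and Gibbard's Theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Money and lotteries are two classical ways around the Gibbard–Satterthwaite theorem. The theorems of Roberts and Gibbard limit what they can achieve: a truthful rule with money and at least three outcomes maximizes an affine function of the values, and a truthful lottery is a mixture of one-agent and two-outcome rules. Both theorems assume truthfulness at every profile. We prove that both survive smoothing, with bounds independent of the number of agents. With money, $m$ alternatives and Gaussian noise, a mechanism whose expected number of manipulators is $\delta$ lies within $Cm\delta^{c}$ of Roberts' class. The proof derives Roberts' theorem from Gaussian isoperimetry. With lotteries and any strictly positive noise, the distance to Gibbard's class is $O(1/\sqrt{\log(1/\delta)})$, and this rate is tight. We also show that, with money and $n$ agents, the least total regret of a mechanism that stays a small constant distance from all truthful ones has order $n^{-1/2}$.

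## 1 Introduction

Much of what social choice theory knows about incentives comes from three theorems. The Gibbard–Satterthwaite theorem says that a truthful deterministic voting rule with three or more outcomes is dictatorial. The other two describe what remains when the designer is given more tools.

The first tool is money. *Roberts' theorem* [22] says that if values are unrestricted and at least three outcomes are possible, then every truthful mechanism maximizes a weighted sum of the values plus constants. Its standard proofs [6, 14] make some values arbitrarily large in order to remove alternatives from contention.

The second tool is randomization. *Gibbard's theorem* [10] says that every truthful lottery rule is a mixture of rules that listen to one agent and rules that choose between two alternatives. Its proof uses truthfulness exactly, including at profiles where everybody ranks the same alternative last.

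Both arguments therefore rely on profiles that would almost never be observed. Xia [25] proposed testing such worst-case statements by the smoothed analysis of Spielman and Teng [24]. An adversary fixes the agents' underlying preferences, independent noise is added, and an axiom need only hold with high probability. Xia showed that some impossibilities disappear under this test, and left other impossibility theorems, including those about incentives, as future work. The issue also arises in practice, since learned mechanisms are trained to have small expected regret and are not exactly truthful [7]. This leads to our question.

**Does tolerating rare manipulations give the designer new rules, once money or lotteries are available?**

**Our Contributions.** We show that it does not, and we quantify the answer. Let $n$ be the number of agents and $m\ge3$ the number of alternatives.

**Theorem 1 (Smoothed Roberts theorem, informal).** *Under Gaussian noise, if the expected number of agents who can gain by lying is $\delta$, then the mechanism agrees with an affine maximizer or a monotone two-outcome rule except with probability $Cm\delta^c$. The constants are universal.*

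**Theorem 2 (Smoothed Gibbard theorem, informal).** *Under strictly positive noise and for fixed $m$, a lottery rule with total expected regret $\delta$ is within $O(1/\sqrt{\log(1/\delta)})$ of a truthful one. This rate is optimal.*

**Theorem 3 (Optimal regret, informal).** *With money, a mechanism at distance $\varepsilon$ from all truthful ones has total expected regret at least $\mathrm{poly}(\varepsilon/m)/\sqrt n$. The dependence on $n$ is optimal.*

None of these theorems assumes anonymity, neutrality or unanimity. To our knowledge, Theorem 1 is the first quantitative form of Roberts' theorem, and Theorem 2 is the first average-case form of Gibbard's full characterization. The two settings behave differently. Moving a distance $\varepsilon$ from the truthful class costs $\mathrm{poly}(\varepsilon)$ in manipulability with money, but only $\exp(-\Theta(\varepsilon^{-2}))$ with lotteries.

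**Proof Techniques.** For Theorem 1 we reduce a mechanism to a tournament of pairwise comparisons with few cycles. Our main technical lemma says that three comparisons with few cycles are nearly parallel halfspaces. The absence of cycles forces the noise sensitivity of each comparison to be accounted for by its linear Hermite coefficients. Borell's isoperimetric theorem permits this only near a halfspace.

For Theorem 2 we prove a spectral gap, uniform in the degree, for the identity that probabilities sum to one. This gives a truthful rule whose probabilities may be negative. Removing the negative values is a large-deviation problem, which determines the rate.

### 1.1 Related Work and Discussions

**Quantitative impossibility theorems.** For deterministic voting under the uniform distribution, Friedgut, Kalai, Keller and Nisan [9] bounded the total manipulation power from below, independently of $n$, when $m=3$. Isaksson, Kindler and Mossel [13] and Mossel and Rácz [20] treated larger $m$, with polynomial losses in $n$. Mossel [18] proved a quantitative Arrow theorem. Alekseev and Filmus [1] extended such stability to all Boolean predicates and to finite predicates in which every coordinate is flexible. Our lemma concerns the constraint $x+y+z=0$ over the reals, which is of neither kind.

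**Smoothed social choice.** Work following [25], such as [8, 26], studies axioms and coalitional influence for broad families of voting rules. We consider arbitrary rules, with payments or randomization.

**Approximate truthfulness.** Birrell and Pass [2] study lotteries whose regret is small at every profile. Leung, Lui and Pass [15] obtain closeness to random dictatorship from approximate efficiency and truthfulness against all i.i.d. beliefs. Transformations such as [5] repair approximate truthfulness, but produce Bayesian incentive compatibility. We assume only a bound under one distribution, and obtain dominant-strategy truthfulness.

**Borrowed ideas.** The use of Harris' inequality to obtain pairwise comparisons comes from [9], and the use of reverse hypercontractivity comes from [18]. Pairwise difference sets appear in the exact proofs [14, 22]. The recognition of halfspaces by their linear coefficients is from [16], and coordinatewise sorting is from [11]. The exact two-agent identity in Appendix D is essentially Gibbard's. The splitting of a sum into a head and a tail follows [17].

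## 2 Preliminaries

**Basic Setting.** The alternatives are $\mathcal A=[m]$ with $m\ge3$. The *regret* $\mathrm{reg}_i$ of agent $i$ at a profile is the supremum of her gains from misreporting.

**Money.** Agent $i$ has values $v_i\in\mathbb R^m$, and we write $v(a)=(v_i(a))_{i\le n}$. A mechanism consists of a measurable rule $f:\mathbb R^{mn}\to\mathcal A$ and measurable payments $p_i$. Agent $i$'s utility is $v_i(f)-p_i$.

The rule is *truthful for $i$* if some payment makes her regret identically zero. Equivalently, $f(v)$ maximizes $v_i(a)-q_a(v_{-i})$ for some prices $q_a\in\mathbb R\cup\{+\infty\}$. The rule is *truthful* if this holds for every $i$. Two kinds of rules are truthful.

- An *affine maximizer* maximizes $\langle w,v(a)\rangle+k_a$ over a nonempty set $W\subseteq\mathcal A$, breaking ties in a fixed order. Here $w\ge0$ and $w\ne0$.
- A *monotone two-outcome rule* chooses between fixed $a$ and $b$ by an increasing function of $v(a)-v(b)$.

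"Increasing" and "decreasing" are always meant weakly.

**Lotteries.** Agent $i$ has a ranking $R_i$, and the rule outputs a lottery $(f_a)_{a\in\mathcal A}$. Regret is maximized over the utility functions $\mathcal A\to[0,1]$ that agree with $R_i$. The rule is truthful for $i$ if her regret is identically zero.

Let $x_i^{ab}$ indicate that $i$ prefers $a$ to $b$, and let $y_i^a=(x_i^{ab})_{b\ne a}$. We use two results of Gibbard [10].

- **(G1)** A rule is truthful for $i$ if and only if every $f_a$, as a function of $R_i$, is an increasing function of $y_i^a$. In his terms, the rule is localized and nonperverse.
- **(G2)** A truthful rule is a mixture of truthful rules, each of which depends on one agent or has at most two outcomes. A component with outcomes $a,b$ depends only on $x^{ab}$.

**Gaussian Tools.** Let $\phi$ be the standard normal density. Let $X,Y$ be standard Gaussian vectors whose coordinate pairs are independent and have correlation $\rho$.

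- **(H)** Bounded increasing functions of independent real variables have nonnegative covariance (Harris' inequality).
- **(B1)** If $|\rho|<1$ and $F,G$ take values in $[0,1]$, then $\mathbb E[F(X)G(Y)]\ge(\mathbb EF\cdot\mathbb EG)^{1/(1-|\rho|)}$ (reverse hypercontractivity [3]).
- **(B2)** If $\rho\ge0$, then among Boolean functions $g$ of a given mean, indicators of halfspaces minimize $\Pr(g(X)\ne g(Y))$ [4].

We also use Hermite and Efron–Stein expansions, for which see [21].

**Sorting.** If $S_1,\dots,S_k$ are contractions for a norm and $S_jF_j=F_j$, then the triangle inequality gives

$$\|F-S_k\cdots S_1F\|\le\sum_j\|F-S_jF\|\le2\sum_j\|F-F_j\|.\tag{1}$$

We apply (1) to two operators, each acting on one block of coordinates of a product space. The first is increasing rearrangement on a Gaussian line. The second is $L^2$ projection onto the increasing functions on a finite preordered probability space [23].

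Both operators preserve means and pointwise order, so both contract $L^1$. The second also contracts $L^2$. Because they preserve order, they preserve monotonicity in the other coordinates.

## 3 Smoothed Analysis Framework and the Main Technical Lemma

**Definition 1 (Noise).** With money, the adversary chooses ground truths $v_i^*\in\mathbb R^m$ and scales $\sigma_i>0$. Then $v_i=v_i^*+\sigma_iG_i$ for independent standard Gaussian vectors $G_i$. With lotteries, as in [25], the adversary chooses distributions $\pi_i$ that give every ranking probability at least $\alpha>0$. Then the rankings $R_i\sim\pi_i$ are drawn independently.

Our bounds hold for every choice of the adversary, and hence for the worst one. The approximating truthful rule may depend on that choice.

**Definition 2 (Distance and defect).** Let $d(f,g)$ be the expected total variation distance between the outcomes of $f$ and $g$. For deterministic rules it equals $\Pr(f\ne g)$. Put

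$$D(f)=\inf_{g\text{ truthful}}d(f,g),\qquad \delta(f)=\sum_{i=1}^n\ \inf_{g\text{ truthful for }i}d(f,g).$$

We call $\delta(f)$ the *defect*. It allows a different repair for each agent, whereas $D(f)$ requires one repair for all agents.

**Proposition 1.** *(a) With money and any payments, $\delta(f)\le\sum_i\Pr(\mathrm{reg}_i>0)$. (b) With lotteries, $\delta(f)\le C(m,\alpha)\sum_i\mathbb E\,\mathrm{reg}_i$.*

The proof is in Appendix A. The next example shows where linearity comes from.

**Example 1.** Suppose the values are standard Gaussians, and put $X^{ab}=(v(a)-v(b))/\sqrt2$. Suppose society prefers $a$ to $b$ exactly when $g_{ab}(X^{ab})=1$. A cycle on $a,b,c$ is then the event

$$g_{ab}(X^{ab})=g_{bc}(X^{bc})=g_{ca}(X^{ca}).$$

The three arguments sum to zero. Thus parallel halfspaces whose thresholds sum to zero almost surely produce no cycle.

Our main lemma is a robust converse.

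**Lemma 1 (Main technical lemma).** *There are universal constants $C,c>0$ with the following property. Let $X,Y,Z$ be standard Gaussian vectors in $\mathbb R^n$ with independent, jointly Gaussian coordinate triples and $X+Y+Z=0$. Let $0<\eta\le1/2$ and $0<\theta\le\eta^C$. Suppose that $g_1,g_2,g_3:\mathbb R^n\to\{0,1\}$ have means in $[\eta,1-\eta]$ and*

$$\Pr\big(g_1(X)=g_2(Y)=g_3(Z)\big)\le\theta.$$

*Then the vectors $b_j=\mathbb E[Xg_j(X)]$ are nonzero. Put $w_j=b_j/\|b_j\|$, and define $t_j$ by $\int_{t_j}^\infty\phi=\mathbb Eg_j$. For all $j,l$, each of*

$$\Pr\big(g_j(X)\ne\mathbf 1[\langle w_j,X\rangle>t_j]\big),\qquad\|w_j-w_l\|,\qquad|t_1+t_2+t_3|$$

*is at most $\eta^{-C}\theta^c$.*

The lemma is itself a quantitative Arrow theorem for cardinal preferences. If nontrivial social comparisons depend only on utility differences and are almost transitive, then they are almost linear in those differences. The proof is in Appendix B.

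## 4 Smoothed Roberts and Gibbard Theorems

**Theorem 1 (Smoothed Roberts theorem).** *There are universal constants $C,c>0$ such that, in the setting with money, for all $m\ge3$, all $n$, every choice of the adversary and every rule $f$,*

$$D(f)\le\inf_g d(f,g)\le Cm\,\delta(f)^c,$$

*where $g$ ranges over affine maximizers and monotone two-outcome rules.*

The proof, in Appendix C, has three steps. We represent $f$ as the winner of a tournament, show that the tournament has few cycles among alternatives that win often, and apply Lemma 1.

We do not use Roberts' theorem. Taking $\delta(f)=0$ recovers it for measurable rules up to a null set, since both classes are closed under limits in $d$.

Theorem 1 also gives a local statement on bounded domains. Suppose a mechanism is truthful on $[0,1]^{mn}$, the ground truth lies in $[s,1-s]^{mn}$, and all scales equal $\sigma$. For each agent, the prices on the box define a rule that is truthful for her and agrees with $f$ almost everywhere in the box. Any extension of $f$ therefore has defect at most $2mn^2e^{-s^2/(2\sigma^2)}$.

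**Theorem 2 (Smoothed Gibbard theorem).** *Fix $m\ge3$ and $\alpha>0$ in the setting with lotteries.*

**Upper bound.** *There is $C=C(m,\alpha)$ such that, for all $n$, every choice of the adversary, and every rule with $\delta(f)\le\delta\le1/2$,*

$$D(f)\le\frac{C}{\sqrt{\log(1/\delta)}}.$$

**Tightness.** *There is $c=c(m)>0$ such that, for every sufficiently small $\delta$, there are $n$ and an anonymous, neutral rule $f$ that under uniformly random rankings satisfy*

$$\delta(f)\le\delta,\qquad\sum_i\Pr(\mathrm{reg}_i>0)\le\delta,\qquad D(f)\ge\frac{c}{\sqrt{\log(1/\delta)}}.$$

The proof is in Appendix D. The tight example is a random dictatorship whose response to each vote is amplified, and which is switched off before any probability becomes negative.

Theorem 2 also covers deterministic voting.

**Corollary 1.** *Suppose a deterministic voting rule $f$ differs with probability at least $\varepsilon$ from every rule that depends on one agent or has at most two outcomes. Then the expected number of agents who can manipulate $f$ is at least $\exp(-C(m,\alpha)/\varepsilon^2)$.*

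*Proof.* For deterministic $f$, the distance $d(f,g)=\mathbb E[1-g_f]$ is affine in $g$. By (G2), a truthful $g$ is a mixture of deterministic rules of the two excluded kinds. Hence $D(f)\ge\varepsilon$. Apply Theorem 2 and Proposition 1(b). ∎

## 5 Optimal Regret for Mechanisms with Money

A mechanism may offer many manipulations, each worth very little. We therefore also consider the total normalized regret

$$r=\sum_i\mathbb E\min(1,\mathrm{reg}_i/\sigma_i).$$

For this measure a loss in $n$ is unavoidable, and we determine it.

**Theorem 3 (Optimal regret).** *There are universal constants $C,c>0$ such that every mechanism with money satisfies*

$$D(f)\le Cm\,(m\sqrt n\,r)^c.$$

*For every $m\ge3$ and infinitely many $n$, some mechanism has $D(f)\ge c$ and $r\le C/\sqrt n$ under standard Gaussian values.*

For fixed $m$, an average normalized regret of $o(n^{-3/2})$ per agent thus forces a mechanism to approach Roberts' class. A regret of $O(n^{-3/2})$ does not. The proof is in Appendix E.

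## 6 Future Work

We have not determined the best exponent in Theorem 1, and our proof of that theorem requires Gaussian noise. We do not know whether the constant in Theorem 2 can be polynomial in $m$ under uniformly random rankings. It would also be interesting to obtain analogues of Theorem 1 for allocation problems, where each agent values only her own bundle.

## Appendix A: Proof of Proposition 1

**(a)** Fix $i$ and $v_{-i}$. Let $q_a$ be the infimum of $p_i$ over the reports that lead to $a$, with $q_a=+\infty$ if there are none. If some $q_a=-\infty$, then the regret is infinite for every $v_i$, and we reset all prices to zero. These infima, like the regret, are universally measurable.

Let $f^i$ maximize $v_i(a)-q_a$, and let $\mathrm{gap}_i$ be the difference between the two largest of these numbers. Then $f^i$ is truthful for $i$, and

$$f\ne f^i\quad\Longrightarrow\quad\mathrm{reg}_i\ge\mathrm{gap}_i.\tag{2}$$

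Since $\mathrm{gap}_i>0$ almost surely, (a) follows.

**(b)** The truthful one-agent rules form a nonempty polytope that depends only on $m$. By Hoffman's bound [12], the distance to a fixed nonempty polyhedron is at most a constant times the largest violation of a defining inequality. For fixed $R_{-i}$, the largest violation is at most $\mathbb E[\mathrm{reg}_i\mid R_{-i}]/\alpha$. Repair $f$ separately for each $R_{-i}$, and average. ∎

## Appendix B: Proof of Lemma 1

All implied constants here are universal. Whenever we need $\theta$ to be small compared with a power of $\eta$, this follows by taking $C$ large. Put $\gamma=\sqrt{2/\pi}$.

**Step 1. Three basic estimates.** Let $0<\varepsilon\le1/2$. Let $M,N$ be centered Gaussian vectors with independent coordinate pairs, variances $1-\varepsilon^2$, and covariance $-1/2+\varepsilon^2$. Their correlation lies in $[-1/2,0]$. Let $H$ be an independent standard Gaussian vector. Both triples

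$$(M+\varepsilon H,\ N-\varepsilon H,\ -M-N),\qquad(M-\varepsilon H,\ N+\varepsilon H,\ -M-N)$$

have the law of $(X,Y,Z)$. Define

$$u_j(h)=\Pr\big(g_j(M+\varepsilon h)=1,\ g_j(M-\varepsilon h)=0\big),$$

$$s_j(h)=u_j(h)+u_j(-h),\qquad\Delta_j(h)=u_j(h)-u_j(-h).$$

When the argument is omitted, it is $H$.

Suppose that $g_1=g_2=1$ on the first triple and $g_1=g_2=0$ on the second. The triples share their third entry, so one of them has three equal outputs. Given $H$, (B1) shows that this situation has probability at least $(u_1(H)u_2(-H))^2$. By symmetry,

$$\mathbb E\big(u_j(H)u_l(-H)\big)^2\le2\theta\qquad(j\ne l).\tag{3}$$

In particular, $\mathbb E\min(u_j(H),u_l(-H))\le(2\theta)^{1/4}$.

Next, $\Delta_j(h)=\mathbb Eg_j(M+\varepsilon h)-\mathbb Eg_j(M-\varepsilon h)$. This operation removes the even Hermite components of $g_j$ and multiplies the component of odd degree $k$ by $2\varepsilon^k$. Since $\operatorname{Var}g_j\le1/4$,

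$$\Delta_j=2\varepsilon\langle b_j,H\rangle+e_j,\qquad\|e_j\|_2\le\varepsilon^3.\tag{4}$$

Finally, $\mathbb Es_j$ is the probability that $g_j$ differs on two Gaussian vectors of correlation $1-2\varepsilon^2$. By (B2), it is at least the same probability for a halfspace with threshold $t_j$. The linear coefficients of that halfspace have norm $\phi(t_j)$. Applying (4) and $s\ge|\Delta|$ to the halfspace gives

$$\mathbb Es_j\ge2\gamma\varepsilon\,\phi(t_j)-\varepsilon^3.\tag{5}$$

We also have $\phi(t_j)\ge\gamma\eta$, by concavity of the Gaussian isoperimetric profile.

**Step 2. Of any two functions, one has a sizable linear part.** Take $\varepsilon=\eta^2/48$. Then (5) gives $\mathbb Es_j\ge\eta\varepsilon$. Fix $j\ne l$.

Let $M_0,N_0,H_1,\dots,H_4$ be independent centered Gaussian vectors. The first two have covariance $(1-2\varepsilon^2)I$, and the others have covariance $2\varepsilon^2I$. Give each $k\le4$ the color

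$$\big(g_j(M_0+H_k),\ g_l(N_0+H_k)\big)\in\{0,1\}^2.$$

The event that colors 1 and 2 differ in the first entry has probability $\mathbb Es_j$. The event that colors 3 and 4 differ in the second entry is independent of it and has probability $\mathbb Es_l$. If both occur, some two colors differ in both entries, because a subset of a square with no opposite corners lies in one side.

For a fixed pair $k,k'$, the vector $(H_k-H_{k'})/(2\varepsilon)$ is standard Gaussian and is independent of $H_k+H_{k'}$. Given that it equals $h$, the two entries differ with probabilities $s_j(h)$ and $s_l(h)$. A union bound over the six pairs gives

$$6\,\mathbb E\min(s_j,s_l)\ge\eta^2\varepsilon^2.$$

On the other hand,

$$\min(s_j,s_l)\le2\min(u_j(H),u_l(-H))+|\Delta_j|+|\Delta_l|.$$

By (3) and (4),

$$\eta^2\varepsilon^2/6\le2(2\theta)^{1/4}+2\varepsilon(\|b_j\|+\|b_l\|)+2\varepsilon^3.$$

The first and last terms on the right are each at most $\eta^2\varepsilon^2/24$. Hence

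$$\max(\|b_j\|,\|b_l\|)\ge\lambda:=\eta^4/2304.$$

**Step 3. Each function is nearly a halfspace.** From now on take $\varepsilon=\theta^{1/8}$. Fix $j$. Step 2, applied to the other two indices, gives $l\ne j$ with $\|b_l\|\ge\lambda$. Since $s_l\ge|\Delta_l|$, estimate (4) gives

$$\Pr(s_l\le\varepsilon^{7/3})\le\Pr(|e_l|\ge\varepsilon^{7/3})+\Pr(|\langle b_l,H\rangle|\le\varepsilon^{4/3})\le2\varepsilon^{4/3}/\lambda.$$

Put $z=\min(u_j(H),u_j(-H))$. By (3), $\mathbb E[zs_l]\le2\sqrt{2\theta}\le3\varepsilon^4$. Therefore

$$\mathbb Ez\le2\varepsilon^{4/3}/\lambda+3\varepsilon^{5/3}.$$

Since $s_j=|\Delta_j|+2z$, we obtain

$$\mathbb Es_j\le2\gamma\varepsilon\|b_j\|+O(\varepsilon^{4/3}/\lambda).$$

Comparison with (5) yields

$$\phi(t_j)-\|b_j\|=O(\varepsilon^{1/3}/\lambda).\tag{6}$$

In particular, $\|b_j\|\ge\eta/2$.

Let $h_j=\mathbf 1[\langle w_j,X\rangle>t_j]$. Since $h_j$ and $g_j$ have the same mean,

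$$\phi(t_j)-\|b_j\|=\mathbb E\big[(h_j-g_j)(\langle w_j,X\rangle-t_j)\big]=\mathbb E\big[|h_j-g_j|\cdot|\langle w_j,X\rangle-t_j|\big].$$

For every $y>0$, it follows that $\Pr(g_j\ne h_j)\le y+(\phi(t_j)-\|b_j\|)/y$. By (6), this probability is $O(\varepsilon^{1/6}/\sqrt\lambda)$.

**Step 4. The halfspaces are nearly parallel.** Write $x_+$ and $x_-$ for the positive and negative parts of $x$. We have $u_j(H)\ge(\Delta_j)_+$ and $u_l(-H)\ge(\Delta_l)_-$. For $j\ne l$, (3) and (4) give

$$\varepsilon\eta\,\mathbb E\min\big(\langle w_j,H\rangle_+,\langle w_l,H\rangle_-\big)\le(2\theta)^{1/4}+2\varepsilon^3=O(\varepsilon^2).$$

Use the identity

$$\min(x_+,y_-)+\min(x_-,y_+)=\tfrac12(|x|+|y|-|x+y|)$$

and the symmetry $H\mapsto-H$. They show that the expectation equals $\gamma(2-\|w_j+w_l\|)/4$, which is at least $\gamma\|w_j-w_l\|^2/16$. Thus $\|w_j-w_l\|^2=O(\varepsilon/\eta)$.

**Step 5. The thresholds nearly cancel.** Changing a unit normal and a threshold by at most $\zeta\le1$ changes a halfspace on a set of Gaussian measure $O(\sqrt\zeta)$. We may therefore replace all three normals by $w_1$. The resulting halfspaces have equal outputs with probability at most $\eta^{-O(1)}\theta^{\Omega(1)}$.

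Put $x=\langle w_1,X\rangle$, $y=\langle w_1,Y\rangle$ and $s=t_1+t_2+t_3$. If $s<0$, all three outputs equal 1 on the triangle

$$x>t_1,\qquad y>t_2,\qquad x+y<t_1+t_2+\min(1,|s|).$$

The density of $(x,y)$ on this triangle is at least $\eta^{O(1)}$, because $|t_j|\le\sqrt{2\log(1/\eta)}$. The case $s>0$ is symmetric, with all outputs equal to 0. Hence

$$\min(1,|s|)^2\le\eta^{-O(1)}\theta^{\Omega(1)}.$$

The right side is less than 1 when $C$ is large, which proves the last bound. ∎

## Appendix C: Proof of Theorem 1

Translating an agent's values and scaling them by a positive number preserves truthfulness for each agent. It also preserves both classes of rules in the theorem. We may therefore assume that the values are standard Gaussians.

Fix $\delta>\delta(f)$, and choose rules $f^i$, truthful for $i$, with $\sum_id(f,f^i)\le\delta$. It suffices to prove the bound in terms of $\delta$. We may assume that $\delta$ is below a universal constant.

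**Step 1. A tournament.** Fix $a<b$ and put $X=X^{ab}$. The vectors

$$U_i=\Big(\tfrac{v_i(a)+v_i(b)}{\sqrt2},\ (-v_i(c))_{c\ne a,b}\Big)$$

are independent standard Gaussian vectors, independent of $X$. Let $F$ and $F'$ indicate $f=a$ and $f=b$. Write $P_a=\mathbb E[F\mid X]$ and $P_b=\mathbb E[F'\mid X]$. Since $FF'=0$, the martingale decomposition of covariance gives

$$-\mathbb E[P_aP_b]=\sum_i\mathbb E\operatorname{Cov}_{U_i}\big(\mathbb E[F\mid X,U_{\le i}],\ \mathbb E[F'\mid X,U_{\le i}]\big).$$

Replacing $f$ by $f^i$ changes the $i$-th term by at most $2d(f,f^i)$. The rule $f^i$ chooses according to prices. Apart from ties, which have probability zero, both $\mathbf 1[f^i=a]$ and $\mathbf 1[f^i=b]$ are therefore increasing in $U_i$. By (H), the new term is nonnegative. Hence

$$\mathbb E[P_aP_b]\le2\delta.\tag{7}$$

Also, $\Pr(f^i=a\mid X)$ is increasing in $X_i$, and $\Pr(f^i=b\mid X)$ is decreasing in $X_i$. By (1), there are an increasing $\tilde P_a$ and a decreasing $\tilde P_b$ within $2\delta$ of $P_a$ and $P_b$ in $L^1$. Define increasing functions

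$$g_{ab}=\mathbf 1[\tilde P_a>\tilde P_b],\qquad g_{ba}(x)=1-g_{ab}(-x).$$

Say that $a$ *beats* $b$ if $g_{ab}(X^{ab})=1$, and that $b$ beats $a$ otherwise. The probability that $f$ selects the loser of this comparison is

$$\mathbb E[P_a(1-g_{ab})+P_bg_{ab}]\le\mathbb E\min(P_a,P_b)+8\delta\le10\sqrt\delta,$$

where we used (7). So the outcome of $f$ beats every other alternative, except with probability $\tau=10m^2\sqrt\delta$.

**Step 2. Few cycles.** Let $\eta=\delta^{c_0}$ for a sufficiently small universal $c_0$. We may assume $m\le\eta^{-1/2}$, since otherwise the theorem is trivial for $c\le c_0/2$. Then $\tau\le\delta^{1/3}\le\eta$. Put

$$W=\{a:\Pr(f=a)\ge2\eta\}.$$

We have $\Pr(f\notin W)\le2m\eta<1$. If $|W|=1$, a constant rule proves the theorem. If $W=\{a,b\}$, the two-outcome rule given by $g_{ab}$ does.

Suppose $|W|\ge3$. For distinct $a,b\in W$, the mean of $g_{ab}$ lies in $[\eta,1-\eta]$. Fix distinct $a,b,c\in W$. Let $K$ be the event that they form a cycle, and let $E$ be the event that $a$ beats every alternative outside $\{a,b,c\}$. Then $\Pr(E)\ge\eta$. On $K\cap E$ no alternative beats all the others, so $\Pr(K\cap E)\le\tau$.

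Put $\bar v=(v(a)+v(b)+v(c))/3$ and $V=\sqrt{3/2}\,(v(a)-\bar v)$. The vector $V$ is standard Gaussian and has correlation $\sqrt{2/3}$ with $v(a)$. The event $K$ depends only on the differences among $v(a),v(b),v(c)$, which are independent of $\bar v$. The event $E$ depends only on $v(a)$ and the values outside the triple. By (B1),

$$\Pr(K\cap E)=\mathbb E\big[\Pr(K\mid V)\Pr(E\mid v(a))\big]\ge(\eta\Pr(K))^6.$$

Thus $\Pr(K)\le\delta^{1/18}/\eta\le\delta^{1/20}$.

**Step 3. One affine maximizer.** Apply Lemma 1 to every triple in $W$, with $\theta=\delta^{1/20}$. For small $c_0$, its hypothesis holds and its errors are at most $\eta^4$.

We obtain normals $w_{ab}=w_{ba}$ and thresholds $t_{ab}=-t_{ba}$ that depend only on the pair. The normals are nonnegative, because the functions $g_{ab}$ are increasing.

Fix distinct $o,o'\in W$. Put $w=w_{oo'}$, $k_o=0$, and $k_a=-\sqrt2\,t_{ao}$ for $a\ne o$. Every pair is connected to $\{o,o'\}$ through at most two triples. Hence

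$$\|w_{ab}-w\|\le2\eta^4,\qquad\big|t_{ab}-(k_b-k_a)/\sqrt2\big|\le\eta^4.$$

Except with probability $O(\eta^2)$, therefore, $a$ beats $b$ exactly when

$$\langle w,v(a)\rangle+k_a>\langle w,v(b)\rangle+k_b.$$

The corresponding affine maximizer on $W$ differs from $f$ with probability at most

$$2m\eta+\tau+O(m^2\eta^2)=O(m\eta).\qquad∎$$

## Appendix D: Proof of Theorem 2

Constants in this appendix depend only on $m$ and $\alpha$.

### D.1 Two lemmas

Let $V_{ia}$ be the space of mean-zero functions of $y_i^a$. Put $\chi_i^{ab}=x_i^{ab}-\mathbb Ex_i^{ab}$ and $\chi_S^{ab}=\prod_{i\in S}\chi_i^{ab}$.

**Lemma 2.** *Let $|S|\ge2$ and $u_a\in\bigotimes_{i\in S}V_{ia}$. There are multiples $h_{ab}$ of $\chi_S^{ab}$, with $h_{ba}=-h_{ab}$, such that*

$$\Big\|u_a-\sum_{b\ne a}h_{ab}\Big\|_2\le C\Big\|\sum_cu_c\Big\|_2,\qquad\|h_{ab}\|_2\le C\sum_c\|u_c\|_2.$$

*The constant does not depend on $|S|$.*

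*Proof.* First let $S=\{i,j\}$, and suppose that $\sum_au_a=0$. Take the mixed difference with respect to an adjacent swap in $R_i$ and an adjacent swap in $R_j$. It vanishes on $u_a$ unless both swaps involve $a$. If the swapped pairs differ, at most one alternative belongs to both. The mixed difference then vanishes on every $u_a$, because their sum is zero.

Every edge of the cube of values of $y_i^a$ is realized by an adjacent swap. Thus the only monomials involving both agents in the multilinear expansion of $u_a$ are $x_i^{ab}x_j^{ab}$. Centering gives $u_a=\sum_bc_{ab}\chi_{\{i,j\}}^{ab}$. Swapping $a,b$ for both agents shows that $c_{ab}=-c_{ba}$.

This describes the kernel of the map $(u_a)\mapsto\sum_au_a$. Its dimension does not depend on the distributions, which range over a compact set. The least nonzero singular value is therefore bounded below. Likewise, for fixed $a$, the Gram matrix of the functions $\chi_{\{i,j\}}^{ab}$ is uniformly positive definite. This proves the case $|S|=2$.

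Now write $S=\{i,j\}\sqcup S'$, and put $e=\|\sum_au_a\|_2$. Expand in an orthonormal basis of functions of the agents in $S'$, and apply the two-agent case to each coefficient. This gives functions $c_{ab}=-c_{ba}$ of those agents such that

$$\Big\|u_a-\sum_b\chi_{\{i,j\}}^{ab}c_{ab}\Big\|_2=O(e).$$

The Gram bound gives $\|c_{ab}\|_2=O(\|u_a\|_2+e)$. Let $\mathcal V_a=\bigotimes_{k\in S'}V_{ka}$. Projecting onto $\mathcal V_a^\perp$ in the coordinates $S'$ and using the Gram bound again shows that $c_{ab}$ is within $O(e)$ of $\mathcal V_a$. By antisymmetry, it is also within $O(e)$ of $\mathcal V_b$.

A function in $V_{ka}\cap V_{kb}$ is invariant under every adjacent swap other than that of $a$ and $b$. It is therefore a multiple of $\chi_k^{ab}$. So exactly one principal angle between these spaces has cosine 1. By compactness, the others have cosine at most $1-c$.

Cosines multiply under tensor products, so the same statement holds for $\mathcal V_a$ and $\mathcal V_b$. Hence $c_{ab}$ is within $O(e)$ of their intersection, which is spanned by $\chi_{S'}^{ab}$. Project $c_{ab}$ onto that line and multiply by $\chi_{\{i,j\}}^{ab}$ to obtain $h_{ab}$. ∎

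The bits of $y_i^a$ need not be positively correlated, so we need a substitute for Harris' inequality.

**Lemma 3.** *If $E_1,\dots,E_m$ are decreasing events in $(y_i^a)_{i\le n}$, then $\Pr(\bigcap_jE_j)\ge\prod_j\Pr(E_j)^C$.*

*Proof.* We find a constant $p>0$ such that

$$\mathbb E\prod_jF_j\ge\prod_j(\mathbb EF_j^p)^{1/p}$$

for all positive decreasing functions $F_j$. Indicators then follow by a limit. Taking a $p$-th power mean in one agent preserves monotonicity in the others. By induction, it suffices to treat $n=1$.

The bottom and top points of the cube each have probability at least $\alpha$. Normalize $F_j$ to equal 1 at the bottom, and write its value at the top as $e^{-o_j}$. Put $o=\max_jo_j$ and $o_*=(2/\alpha)\log(1/\alpha)$. Take $p\le1/o_*$.

If $o\ge o_*$, the left side is at least $\alpha$. The right side is at most

$$\big(1-\alpha(1-e^{-po_*})\big)^{1/p}\le e^{-\alpha o_*/2}=\alpha.$$

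If $o<o_*$, then $u=\sum_j\log F_j$ is bounded by a constant and has variance at least $\alpha^2o^2$. Hence $\log\mathbb Ee^u\ge\mathbb Eu+co^2$. By Hoeffding's lemma, the logarithm of the right side is at most $\mathbb Eu+mpo^2/8$. It suffices to take $p\le8c/m$. ∎

### D.2 The upper bound

We may assume that $\delta$ is sufficiently small. Choose $f^i$, truthful for $i$, with $\sum_id(f,f^i)\le\delta$.

**Step 1. Decomposition.** By (G1) and (1), each $f_a$ is within $2\delta$ in $L^1$ of an increasing $[0,1]$-valued function $g_a$ of $(y_i^a)_i$. Hence both $\|f_a-g_a\|_2$ and $\|\sum_ag_a-1\|_2$ are $O(\sqrt\delta)$.

Apply Lemma 2 to the Efron–Stein components of $(g_a)$ for every $S$ with $|S|\ge2$, and sum using orthogonality. We obtain functions $h^0_{ab}=-h^0_{ba}$ of $x^{ab}$, of norm $O(1)$. Their sum $\sum_bh^0_{ab}$ is within $O(\sqrt\delta)$ in $L^2$ of the part of $f_a$ of degree at least two.

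For degree one, put

$$\ell_{ia}=\mathbb E[f^i_a\mid R_i]-\mathbb Ef^i_a.$$

This function is increasing in $y_i^a$, and $\sum_a\ell_{ia}=0$. It differs from the corresponding component of $f_a$ by $O(d(f,f^i))$. In particular, $\sum_i\|\ell_{ia}\|_2^2=O(1)$.

Let $\lambda_{iab}\ge0$ be the smallest increase of $\ell_{ia}$ under an adjacent swap that raises $a$ above $b$. Whatever $a$ gains in such a swap is lost by $b$, so $\lambda_{iab}=\lambda_{iba}$. Define

$$\psi_{ia}=\ell_{ia}-\sum_b\lambda_{iab}\chi_i^{ab},\qquad h_{ab}=h^0_{ab}+\sum_i\lambda_{iab}\chi_i^{ab},$$

$$F_a=\mathbb Ef_a+\sum_i\psi_{ia}+\sum_bh_{ab}.$$

Then $\|F_a-f_a\|_2=O(\sqrt\delta)$ and $\|h_{ab}\|_2=O(1)$. Also $\sum_a\psi_{ia}=0$ and $h_{ba}=-h_{ab}$. Each $\psi_{ia}$ has mean zero and is increasing in $y_i^a$. For every $b\ne a$, some adjacent swap of $a$ and $b$ leaves $\psi_{ia}$ unchanged.

**Step 2. Making the pairwise terms increasing.** Fix $a<b$, and put $L=\lceil1/\alpha\rceil$. Let $\nu_i$ be supported on the two rankings of a swap of $a,b$ that leaves $\psi_{ia}$ unchanged. Choose its weights so that $x_i^{ab}$ has the same law as under $\pi_i$. We can write

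$$\pi_i=\tfrac1L\nu_i+\big(1-\tfrac1L\big)\pi_i'$$

for a distribution $\pi_i'$. Let $I$ be the random set of agents who draw from $\nu_i$. Then $I$ is independent of $x^{ab}$.

Condition on $I$ and on the rankings outside $I$. On the remaining cube, $F_a-h_{ab}$ is constant and $g_a$ is increasing. Let $S_I$ be the projection onto functions of $x^{ab}$ that increase in the coordinates $I$. It follows that

$$\mathbb E_I\|h_{ab}-S_Ih_{ab}\|_2^2\le\|F_a-g_a\|_2^2=O(\delta).$$

Give each agent an independent uniform label in $[L]$. Each of the $L$ classes has the law of $I$. By (1), for some labeling, the $L$ successive projections move $h_{ab}$ by $O(\sqrt\delta)$ in total. The resulting function is increasing.

Replace $h_{ab}$ by this function and $h_{ba}$ by its negative, and update $F$. All the bounds in Step 1 remain valid. Now $F$ satisfies the monotonicity in (G1) and sums to one, but it may take negative values.

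**Step 3. A lower-tail event.** Let $T=\lfloor c_1\log(1/\delta)\rfloor$ for a small constant $c_1$. Put $\omega_{ia}=-\min\psi_{ia}$. The minimum is attained when $a$ is ranked last. Since $\psi_{ia}$ has mean zero, its range has length at most $\omega_{ia}/\alpha$.

For each $a$, select the $T$ agents with the largest $\omega_{ia}$, or all agents if $n<T$. Let $J$ be the union of these sets, and put

$$\tau_a^2=\sum_{i\notin J}\omega_{ia}^2.$$

Fix $a$. Set $s_i=1$ on $J$, and $s_i=\min(1,\sqrt T\,\omega_{ia}/\tau_a)$ outside $J$, taking this to be zero if $\tau_a=0$. Then

$$\sum_is_i^2\le(m+1)T,\qquad\sum_is_i\omega_{ia}\ge\sqrt T\,\tau_a.\tag{8}$$

To see the second inequality, suppose first that no $s_i$ outside $J$ is truncated. Then those terms sum to $\sqrt T\,\tau_a$. Otherwise, each of the $T$ largest $\omega_{ia}$ exceeds $\tau_a/\sqrt T$.

Tilt the distribution by forcing agent $i$, with probability $s_i$, to use a fixed ranking with $a$ last. The density of the tilted law has second moment at most $\exp(\sum_is_i^2/\alpha)=e^{O(T)}$. Under the tilted law, $\sum_i\psi_{ia}$ has mean $-\sum_is_i\omega_{ia}$ and variance at most $\tau_a^2/(4\alpha^2)$. By Chebyshev's inequality, the event

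$$\sum_i\psi_{ia}\le-\sum_is_i\omega_{ia}+\tau_a/\alpha\tag{9}$$

has tilted probability at least $3/4$. By Cauchy–Schwarz, its original probability is at least $e^{-O(T)}$.

Let $q_{ab}$ be the smallest number with $\Pr(h_{ab}\le q_{ab})\ge e^{-T}$. Event (9) and the events $\{h_{ab}\le q_{ab}\}$, for $b\ne a$, are all decreasing in $(y_i^a)_i$. By Lemma 3, they hold together with probability at least $e^{-O(T)}$.

Since $f_a\ge0$, we also have $\Pr(F_a\le-T^{-1/2})=O(\delta T)$. This is smaller than the preceding probability when $c_1$ and $\delta$ are small. So some profile satisfies all those events and has $F_a>-T^{-1/2}$. Therefore

$$\mathbb Ef_a+\sum_bq_{ab}-\sum_is_i\omega_{ia}+\tau_a/\alpha\ge-T^{-1/2}.\tag{10}$$

A median of $h_{ab}$ is $O(1)$ in absolute value and lies in $[q_{ab},-q_{ba}]$. In particular, $q_{ab}\le O(1)$. Now (8) and (10) give $(\sqrt T-1/\alpha)\tau_a\le O(1)$, so

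$$\tau_a=O(T^{-1/2}).$$

**Step 4. Repair.** Let $\tilde h_{ab}$ be $h_{ab}$ clipped to $[q_{ab},-q_{ba}]$. Clipping preserves monotonicity and antisymmetry. It changes $h_{ab}$ with probability at most $2e^{-T}$, and by no more than its distance to a median. By Cauchy–Schwarz, the $L^1$ change is $O(e^{-T/2})$. Put

$$\tilde F_a=\mathbb Ef_a+\sum_{i\in J}\psi_{ia}+\sum_b\tilde h_{ab}.$$

The omitted sum has $L^2$ norm at most $\tau_a/\alpha$, so $\|\tilde F_a-f_a\|_1=O(T^{-1/2})$. By (10), at every profile,

$$\tilde F_a\ge\mathbb Ef_a-\sum_{i\in J}\omega_{ia}+\sum_bq_{ab}\ge-\varepsilon,$$

where $\varepsilon=O(T^{-1/2})$ can be chosen independently of $a$.

The numbers $(\tilde F_a+\varepsilon)/(1+m\varepsilon)$ are nonnegative and sum to one. They define a truthful rule by (G1). Its distance from $f$ is $O(T^{-1/2})$, as required.

### D.3 Tightness

Let the rankings be uniform. Take $\varepsilon$ small and $n=\lceil K/\varepsilon^2\rceil$, where $K$ is a large constant. Put

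$$B_a=\frac1{\sqrt n}\sum_i\Big(\mathbf 1[R_i\text{ ranks }a\text{ first}]-\frac1m\Big).$$

Let $f_a=1/m+\varepsilon B_a$ when $\max_b|\varepsilon B_b|\le1/m$, and let $f$ be uniform otherwise.

If $\max_b|\varepsilon B_b|\le1/(2m)$, then no single misreport leaves the first region. A misreport can then only move probability away from the agent's favorite, so nobody gains. By Hoeffding's inequality,

$$\sum_i\Pr(\mathrm{reg}_i>0)\le2mn\,e^{-1/(2m^2\varepsilon^2)}=e^{-\Omega(\varepsilon^{-2})}.$$

By Proposition 1(b), the defect satisfies a bound of the same form.

Fix $a$, and define

$$\xi_i=\mathbf 1[R_i\text{ ranks }a\text{ first or last}]-\frac2m,\qquad\Phi=\frac1{\sqrt n}\sum_i\xi_i,\qquad\Psi=\operatorname{sign}\Phi-\mathbb E\operatorname{sign}\Phi.$$

Reversing a ranking preserves $\xi_i$ and flips every $x_i^{bc}$. Hence $\Psi$ is independent of each vector $x^{bc}$. By symmetry and orthogonality, $\|\mathbb E[\Psi\mid R_i]\|_2\le n^{-1/2}$. It follows from (G2) that every truthful $g$ satisfies

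$$|\mathbb E[g_a\Psi]|\le n^{-1/2}.$$

On the other hand, $\mathbb E[B_a\mid\xi]=\Phi/2$, so $\mathbb E[B_a\Psi]=\mathbb E|\Phi|/2$. This is bounded below, because $\Phi$ has a fixed positive variance and a bounded fourth moment. The region where $f$ is switched off contributes only $o(\varepsilon)$. Thus $\mathbb E[f_a\Psi]\ge c\varepsilon$.

Since $|\Psi|\le2$, we obtain

$$2d(f,g)\ge c\varepsilon-n^{-1/2}\ge c\varepsilon/2$$

for large $K$. Taking $\varepsilon$ to be a small constant multiple of $1/\sqrt{\log(1/\delta)}$ completes the proof. ∎

## Appendix E: Proof of Theorem 3

**Upper bound.** Normalize the values to be standard Gaussians, scaling prices and regrets accordingly. Put $\kappa=(m\sqrt n\,r)^{1/2}$. We may assume $0<\kappa\le1$, since $\kappa=0$ is covered by Theorem 1 and Proposition 1.

Take the rules $f^i$ from Appendix A. Put $e_i=\Pr(f\ne f^i)$ and $e=\sum_ie_i$. By (2), for $0<t\le1/2$,

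$$e\le r/t+\sum_i\Pr(\mathrm{gap}_i\le t).$$

Let $z_{ia}\in[-\infty,\infty]$ be the threshold above which $v_i(a)$ makes $f^i$ choose $a$. It is independent of $v_i(a)$. The event $\mathrm{gap}_i\le t$ requires $v_i(a)\in[z_{ia},z_{ia}+t]$ for some $a$. For every $z$,

$$\int_z^{z+t}\phi=O\big(t\phi(z)+t^3\big).$$

Indeed, the density on this interval is $O(\phi(z))$ if $z\ge-1/t$, and $O(t^2)$ otherwise. Moreover,

$$\mathbb E\phi(z_{ia})=\mathbb E\big[v_i(a)\mathbf 1[f^i=a]\big]\le\mathbb E\big[v_i(a)\mathbf 1[f=a]\big]+\sqrt{e_i}.$$

By Cauchy–Schwarz, the sum of the right side over $i$ is at most $\sqrt n+\sqrt{ne}$. Hence

$$e\le r/t+O\big(mt(\sqrt n+\sqrt{ne}+nt^2)\big).$$

Take $t=\kappa/(m\sqrt n)$. Then $e=O(\kappa+\kappa\sqrt e)$, so $\delta(f)\le e=O(\kappa)$. Theorem 1 gives the bound.

**Tightness.** We use a result of Mossel and O'Donnell [19], based on a construction of Talagrand. For infinitely many $n$, there is an increasing Boolean function $Q$ whose value changes with probability $\Omega(1)$ when each of its uniform input bits is flipped independently with probability $n^{-1/2}$.

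Fix distinct $a,b,c$. Let $f$ choose $a$ if $Q$ equals 1 on the bits

$$\mathbf 1[X_i^{ab}+t\,v_i(c)>0],$$

and let it choose $b$ otherwise. There are no payments.

Resampling $v(c)$ flips these bits independently with probability $\pi^{-1}\arccos(1/(1+t^2))$. Choose $t=\Theta(n^{-1/2})$ to make this probability $n^{-1/2}$. In the notation of Appendix C, we then have $\mathbb E[P_aP_b]=\Omega(1)$.

By (7), this quantity is zero for a truthful rule $g$. It changes by at most $2d(f,g)$ when $f$ is replaced by $g$. Thus $D(f)=\Omega(1)$.

Agent $i$ has positive regret only if her bit is pivotal and $|X_i^{ab}|\le t|v_i(c)|$. In that case her regret is at most $\sqrt2\,|X_i^{ab}|$. Her expected regret is therefore $O(t^2)$ times her influence on $Q$. The influences of an increasing Boolean function sum to at most $\sqrt n$ [21]. Hence $r=O(t^2\sqrt n)=O(n^{-1/2})$. ∎
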